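\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks, citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}
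\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title[Termination of flips for varieties of general type]{On termination of flips for varieties of general type in positive and mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, in every dimension and every characteristic $p>0$, that any minimal model program for a klt pair of general type terminates, as soon as the pair we start from is strongly F-regular or has a log resolution. For smooth varieties of general type the result is thus unconditional. It also holds over a base, for pseudo-effective pairs with big boundary, and for lifts of smooth varieties of general type to mixed characteristic. The proof uses Wronskians in place of vanishing theorems.
\end{abstract}

\maketitle

\section{Introduction}
Termination of flips in positive characteristic has so far been accessible only in low dimensions. For fourfolds in characteristic $p>5$, and assuming resolution of singularities, Hacon and Witaszek showed that the semi-stable minimal model program (mmp) terminates when the Kodaira dimension is non-negative (\cite[Theorem 1.2]{HW23}), and Xie and Xue extended their result to further semi-stable fourfolds (\cite{XX21}). Over the complex numbers much more is known. Following work of Han, Qi, Liu, and Zhuang (\cite{HQZ25}, \cite{HLZ25}), Hashizume recently proved that every mmp for a klt pair of general type, or with big boundary, terminates (\cite{Has26}). This development rests on \cite{BCHM10} and on the theory of normalised volumes, and hence on vanishing theorems which are false in characteristic $p$. There, even the cone theorem for fourfolds is a recent and conditional result (\cite{Wal26}).

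In this article we prove termination for pairs of general type in all dimensions and all positive characteristics.

\begin{theorem}\label{t-main}
Let $(X,\Delta)$ be a $\Q$-factorial klt pair over a perfect field $k$ of characteristic $p>0$, projective over a quasi-projective variety $U$. Assume that $(X,\Delta)$ is strongly F-regular or has a log resolution, and that one of the following holds:
\begin{enumerate}
\item $K_X+\Delta$ is big over $U$;
\item $\Delta$ is big over $U$ and $\kappa(K_X+\Delta/U)\geq 0$;
\item $U=\Spec k$, $\Delta$ is big, and $K_X+\Delta$ is pseudo-effective.
\end{enumerate}
Then every sequence of steps of a $(K_X+\Delta)$-mmp over $U$ is finite.
\end{theorem}
\noindent Only the first pair is subject to the assumption on F-regularity or resolutions; we never resolve the later models. The theorem is about termination alone: we do not construct contractions or flips. In contrast to \cite{Has26}, we do not treat pairs with big boundary for which $K_X+\Delta$ is not pseudo-effective.

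Three special cases of (1) deserve mention: smooth projective varieties of general type, the mmp over a birational base, and the semi-stable mmp for a family of varieties of general type over a curve. In the last case the curve need not be local, so the theorem also excludes infinite sequences of flips lying in different fibres, a possibility raised in the introduction to \cite{HW23}.

Our second result concerns the mmp on a lift to characteristic zero. For lifts of threefolds, this is the mmp used in \cite[Theorem 1.3]{HW23} to study liftability of minimal models.

\begin{theorem}\label{t-mixed}
Let $R$ be a DVR of mixed characteristic with perfect residue field, and let $\XX$ be a normal $\Q$-factorial scheme, flat and projective over $R$. Suppose that the special fibre $X$ is a terminal variety with $K_X$ big, and that $X$ is strongly F-regular or has a log resolution. Then every sequence of steps of a $K_{\XX}$-mmp over $R$ is finite.
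\end{theorem}
\noindent This applies to every smooth projective family of varieties of general type over $R$, whatever its dimension and residue characteristic.

\subsection*{The idea of the proof of Theorem \ref{t-main}}
The main work is to bound the numerical data of a sequence of flips. We use strict transforms to identify the spaces $N^1(X_i/U)$ of all the models with $N^1(X/U)$.

\begin{theorem}[{cf.\ Propositions \ref{p-denominators} and \ref{p-classes}}]\label{t-bounded}
Let $(X,\Delta)$ be as in Theorem \ref{t-main}, with $k$ algebraically closed. There exist an integer $r>0$ and a finite set of rays in $N^1(X/U)^\vee$ with the following property. In every sequence of flips over $U$ starting from $(X,\Delta)$, the log discrepancies of all the pairs lie in $\frac1r\Z$, and every flipping curve spans one of these rays.
\end{theorem}

Termination follows formally. The log discrepancy of a fixed divisor $E$ is non-decreasing and bounded, so only finitely many flips change it. The negativity lemma shows that the ray of the \emph{last} such flip can never be flipped again. An infinite sequence would therefore exhaust the finite supply of rays. We claim no priority for this formal step, which does not depend on the characteristic.

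The starting point for Theorem \ref{t-bounded} is an observation of \cite{HQZ25}: bigness supplies a large linear series whose members stay uniformly mildly singular along the mmp. Over $\mathbb C$, this bounds local volumes from below. The Cartier indices are then bounded by a theorem of Xu and Zhuang (\cite[Corollary 1.4]{XZ21}), and the fibres of flips are bounded in \cite{HQZ25} through the volumes of relative cones.

We replace this theory by a direct construction. On a suitable cone over $X_i$, or over the base of a flip, we degenerate the powers of the ideal of a general point or curve, much as in the proof of the upper bound for local volumes in \cite{LX19}. The colengths of the limiting filtration are known exactly. In characteristic zero one would now appeal to semicontinuity of log canonical thresholds. Instead, we note that the limit is still stable under Wronskians, and that this alone produces a valuation of bounded log discrepancy dominating it (Proposition \ref{p-valuation}). Counting sections gives both parts of Theorem \ref{t-bounded}. No cyclic covers are taken, so indices divisible by $p$ need no special care.

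\subsection*{Mixed characteristic}
Our Wronskians require a ground field, and we do not know the analogue of Theorem \ref{t-main} for arbitrary klt pairs over a DVR. We obtain Theorem \ref{t-mixed} by restricting the mmp to the special fibre. The restricted models need not be $\Q$-factorial, which is why Sections \ref{s-bounded} and \ref{s-termination} work with a finitely generated group of $\Q$-Cartier divisors.

\section{Preliminaries}
Until Subsection \ref{ss-proof}, the field $k$ is algebraically closed of characteristic $p>0$. We follow \cite{KM98} and \cite{Kol13} for the terminology of the mmp. A \emph{pair} $(X,\Delta)$ is a normal variety together with a $\Q$-divisor $\Delta\geq 0$ for which $K_X+\Delta$ is $\Q$-Cartier, and $a_E(X,\Delta)$ is the log discrepancy of a prime divisor $E$ over $X$. A \emph{step of the mmp} over $U$ is a divisorial contraction, or the flip of a flipping contraction, where the contraction has relative Picard rank one. Its source and target are $\Q$-factorial, and all varieties involved are projective over $U$.

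All valuations are real and trivial on $k$. A \emph{valuation on $X$} is a valuation of $k(X)$ having a centre on $X$. Birational varieties which are proper over $U$ carry the same valuations. For such a valuation $v$ and a $\Q$-Cartier $\Q$-divisor $D$, we set $v(D)=v(h)/m$, where $h$ is a local equation of $mD$ at the centre of $v$.

\subsection{Log discrepancies of valuations}
We define log discrepancies through differential forms, following the idea of Temkin's K\"ahler seminorm (\cite{Tem16}). Let $F/k$ be a function field of dimension $n$, and put $\omega_F=\bigwedge^n\Omega_{F/k}$. For a separating transcendence basis $x=(x_1,\dots,x_n)$, write
\[
dx=dx_1\wedge\dots\wedge dx_n,\qquad \dlog x=\frac{dx}{x_1\cdots x_n},\qquad \partial_x=(dx)^{-1}\in\omega_F^{-1}.
\]
For $e\geq 1$, a non-zero $\theta\in\omega_F^{-e}$, and a valuation $v$ of $F$, set
\[
A_\theta(v)=\sup_x\Big(-\tfrac1e\, v\big(\theta\cdot(\dlog x)^e\big)\Big)\in(-\infty,\infty].
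\]
Clearly $A_{\theta^j}=A_\theta$ and $A_{f\theta}(v)=A_\theta(v)-v(f)/e$.

If $v$ is a valuation on $X$, we put $a(v;X,\Delta)=A_\theta(v)$, where $\theta$ generates $\OO_X(-e(K_X+\Delta))$ at the centre of $v$. Equivalently, fixing $0\neq\omega\in\omega_F$ and taking $K_X=\dv\omega$,
\begin{equation}\label{e-discrepancy}
a(v;X,\Delta)=A_{\omega^{-1}}(v)-v(K_X+\Delta).
\end{equation}
We shall not need to compare this with other definitions in the literature. We begin with an Izumi-type inequality.

\begin{lemma}\label{l-izumi}
Let $O$ be the local ring of a smooth variety at a closed point, with regular parameters $y_1,\dots,y_n$, and let $F$ be a finite separable extension of $\Frac O$. Let $v$ be a valuation of $F$ which is non-negative on $O$, and suppose that $A=A_{\partial_y}(v)$ is finite. Then $\sum_j v(y_j)\leq A$, and $v(f)\leq pn\mult(f)A$ for every non-zero $f\in O$.
\end{lemma}
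\begin{proof}
The first inequality is the case $x=y$ of the definition. Replacing $y_j$ by $f$ in this basis, we get $v(\partial_jf)\geq v(f)-A$, where $\partial_j=\partial/\partial y_j$. Write $f=\sum_\alpha f_\alpha^py^\alpha$ with $f_\alpha\in O$ and $0\leq\alpha_j<p$. Then
\[
f_\alpha^p=\pm(\partial_1\cdots\partial_n)^{p-1}\Big(f\prod_jy_j^{p-1-\alpha_j}\Big),
\]
and so $v(f)+nA\leq p\,(v(f_\alpha)+nA)$. Some $f_\alpha$ has multiplicity at most $\mult(f)/p$. If $f$ is not a unit, we thus reach a unit after $s$ such steps, where $p^s\leq p\mult(f)$. Hence $v(f)\leq p^snA$.
\end{proof}

\begin{defn}
A pair $(X,\Delta)$ is \emph{uniformly klt} if for every $h\in k(X)^\times$ there is $C>0$ such that $v(h)\leq C\,a(v;X,\Delta)$ for all valuations $v$ on $X$.
\end{defn}
\noindent Taking $h=1$ shows that $a(v;X,\Delta)\geq 0$. Taking local equations and their inverses shows that $|v(D)|$ is bounded by a constant multiple of $a(v;X,\Delta)$, for every fixed $\Q$-Cartier $\Q$-divisor $D$.

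\begin{lemma}\label{l-uniform}
A pair $(X,\Delta)$ is uniformly klt in each of the following cases:
\begin{enumerate}
\item it is klt and has a log resolution;
\item it is strongly F-regular;
\item it is birational over $U$ to a uniformly klt pair $(Y,\Delta_Y)$, both are proper over $U$, and on a common model the pullback of $K_Y+\Delta_Y$ is at least that of $K_X+\Delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (3) is immediate from (\ref{e-discrepancy}). In (1) and (2) we need only consider $v$ with $a(v)=a(v;X,\Delta)$ finite.

(1) Let $K_Y+\Delta_Y$ be the pullback of $K_X+\Delta$ to a log resolution, and pick $0<\epsilon\leq 1$ such that the coefficients of $\Delta_Y$ are at most $1-\epsilon$. Choose a closed point in the closure of the centre of $v$ on $Y$, and parameters $y$ there which include equations of the components of $\Delta_Y$. By Lemma \ref{l-izumi},
\[
a(v)=A_{\partial_y}(v)-v(\Delta_Y)\geq\epsilon A_{\partial_y}(v).
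\]
On each member of a finite affine cover of $Y$, write $h=f/f'$ with $f$ and $f'$ regular. The multiplicities of $f$ are bounded and $v(h)\leq v(f)$, so we conclude by the second part of Lemma \ref{l-izumi}.

(2) We may assume that $X=\Spec R$ and $h\in R$. By strong F-regularity, there are a power $q>1$ of $p$ and a $q^{-1}$-linear map $\phi\colon R(\lceil(q-1)\Delta\rceil)\to R$ with $\phi(h)=1$. By duality, $\phi(f)\omega=\Tr(f\sigma\omega^q)$ for all $\omega\in\omega_F$, where $\Tr$ is the iterated Cartier operator and $\sigma$ is a section of $\OO_X((1-q)K_X-\lceil(q-1)\Delta\rceil)$. In particular, $A_\sigma(v)\leq a(v)$.

Choose a basis $x$ attaining the supremum $A_\sigma(v)$ up to $\epsilon>0$. Replacing $x_j$ by $f$ shows that $v(x_j\partial_jf)\geq v(f)-\epsilon$ for all $f\in F$, where now $\partial_j=\partial/\partial x_j$. The Cartier operator sends $f\dlog x$ to $f_0\dlog x$, where $f_0^p=\prod_j(1-(x_j\partial_j)^{p-1})f$. Thus $v(f)+n\epsilon\leq p\,(v(f_0)+n\epsilon)$. Iterating this, starting from $f=h\sigma(\dlog x)^{q-1}$ and ending with $\phi(h)=1$, we obtain
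\[
v(h)-(q-1)A_\sigma(v)\leq v(f)\leq(q-1)n\epsilon.
\]
Hence $v(h)\leq(q-1)a(v)$.
\end{proof}

\begin{lemma}\label{l-polynomials}
Let $(X,\Delta)$ be uniformly klt and let $y$ be a separating transcendence basis of $k(X)$. There is $C_y>0$ such that $v(f)\leq C_y\,l\,a(v;X,\Delta)$ for every valuation $v$ on $X$, every $l\geq1$, and every non-zero $f\in k[y]$ of degree at most $l$.
\end{lemma}
\begin{proof}
Put $z_j=y_j^{-1}$ if $v(y_j)<0$, and $z_j=y_j$ otherwise. Multiplying $f$ by $z_j^l$ for each index of the first kind gives $\tilde f\in k[z]$ of degree at most $nl$, with $v(f)\leq v(\tilde f)$. Lemma \ref{l-izumi}, applied at a closed point in the closure of the centre of $v$ on $\Spec k[z]$, gives $v(\tilde f)\leq pn^2l\,A_{\partial_z}(v)$. Finally, $A_{\partial_z}(v)=a(v;X,\Delta)+v(h)/e$, where $e$ is fixed and $h$ belongs to a finite set of rational functions, indexed by the choices of $z$ and the members of an affine cover of $X$.
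\end{proof}

\subsection{Wronskians}
Let $F$ be a function field of dimension $N$. For $T\geq 1$, put
\[
M=\binom{N+T}{N},\qquad e_T=\binom{N+T}{N+1}=\frac{MT}{N+1}.
\]
There are $M$ multi-indices $\alpha\in\Z_{\geq0}^N$ with $|\alpha|\leq T$, and the sum of their lengths is $Ne_T$. Let $\partial^{[\alpha]}$ be the Hasse derivatives with respect to a separating basis $x$. The \emph{Wronskian} of $f_1,\dots,f_M\in F$ is
\[
W_T(f_1,\dots,f_M)=\det\big(\partial^{[\alpha]}f_s\big)_{|\alpha|\leq T,\,1\leq s\leq M}\cdot(dx)^{e_T}\in\omega_F^{e_T}.
\]
It is the exterior product of the $T$-jets of the $f_s$ in the module of principal parts. That module has graded pieces $\mathrm{Sym}^j\Omega_{F/k}$, $0\leq j\leq T$, so its determinant is $\omega_F^{e_T}$ and $W_T$ does not depend on $x$. The map $W_T$ is $k$-multilinear, and multiplying all its arguments by $g$ multiplies it by $g^M$.

Let $g=(g_0,\dots,g_N)$ satisfy $W_1(g)\neq0$. Then $x_j=g_j/g_0$ form a separating basis, and
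\begin{equation}\label{e-w1}
W_1(g)=\pm g_0^{N+1}dx=\pm g_0\cdots g_N\dlog x.
\end{equation}
The matrix $(\partial^{[\alpha]}x^\beta)_{|\alpha|,|\beta|\leq T}$ is unitriangular. Therefore the $M$ monomials of degree $T$ in $g_0,\dots,g_N$ have Wronskian
\begin{equation}\label{e-monomials}
W_T\big(g^\beta : |\beta|=T\big)=\pm g_0^{MT}(dx)^{e_T}=\pm W_1(g)^{e_T}.
\end{equation}

\section{Constructing valuations}
In this section $S$ is a normal finitely generated $k$-domain of dimension $N\geq1$. We let $\Theta_e(S)$ be the dual of the $S$-module $(\bigwedge^N\Omega_{S/k})^{\otimes e}$, viewed inside $\omega_{\Frac S}^{-e}$. A \emph{filtration} is a descending sequence of ideals $(\fa_m)_{m\in\Z}$ with $\fa_0=S$, $\fa_1\neq S$, and $\fa_m\fa_{m'}\subseteq\fa_{m+m'}$.

\begin{defn}
A filtration is \emph{Wronskian} if, for all $T\geq1$, $\theta\in\Theta_{e_T}(S)$, and $f_s\in\fa_{m_s}$, we have
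\[
\theta\cdot W_T(f_1,\dots,f_M)\in\fa_{m_1+\dots+m_M-Ne_T}.
\]
\end{defn}

When $S$ is $\Z$-graded, $\ini(\fa)$ denotes the homogeneous ideal spanned by the components of lowest degree of the non-zero elements of an ideal $\fa$.

\begin{lemma}\label{l-filtrations}\leavevmode
\begin{enumerate}
\item If $\fp$ is a prime in the smooth locus of $S$, then its symbolic powers $\fp^{(m)}$ form a Wronskian filtration.
\item For every maximal ideal $\fm$ of $S$, there is a Wronskian filtration with $\fa_1=\fm$ and $\dim_kS/\fa_m=\binom{m+N-1}{N}$ for all $m\geq1$.
\item If $S$ is $\Z$-graded, $\fa_\bullet$ is Wronskian, and $\ini(\fa_1)\neq S$, then $\ini(\fa_\bullet)$ is Wronskian.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The function $\theta W_T(f)$ is regular on the smooth locus, so it lies in $S$. In \'etale coordinates near $\fp$, the operator $\partial^{[\alpha]}$ lowers the $\fp$-adic order by at most $|\alpha|$. It remains to expand the determinant.

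(2) Choose a smooth curve with local ring $O$ at a closed point, and a map $\Spec O\to\Spec S$ sending the closed point to $\fm$ and the generic point into the smooth locus. It defines a smooth rational point $\fq$ of $S\otimes_k\Frac O$. Put $I_m=\fq^m\cap(S\otimes_kO)$. Since $(S\otimes_kO)/I_1=O$ and $I_1^m\subseteq I_m$, the $O$-module $(S\otimes_kO)/I_m$ is finite. It is torsion-free, hence free of rank $\binom{m+N-1}{N}$. The $O$-multilinear extension of $\theta W_T$ satisfies the required inclusion for $I_\bullet$, by the computation in (1) over the field $\Frac O$. Take $\fa_m$ to be the image of $I_m$ in $S$.

(3) The module $\Theta_{e_T}(S)$ is graded, and $(\theta,f_1,\dots,f_M)\mapsto\theta W_T(f)$ is multilinear and $\mathbb G_m$-equivariant. We may thus assume that $\theta$ is homogeneous and that $f_s$ is the lowest component of some $\tilde f_s\in\fa_{m_s}$. Then $\theta W_T(f)$ is zero or the lowest component of $\theta W_T(\tilde f)$.
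\end{proof}

The next proposition is our substitute for inversion of adjunction. The localisation used in Step 3 is the one in Berkovich's proof that the spectrum of a Banach ring is non-empty (cf.\ \cite[Theorem 1.2.1]{Ber90}). The point here is that it preserves an inequality for Jacobians.

\begin{proposition}\label{p-valuation}
Let $\fa_\bullet$ be a Wronskian filtration. Suppose that there exist a non-zero $c\in S$ with $S[1/c]$ smooth, an ideal $I$, and an integer $d\geq1$, such that $S/(I+cS)$ has Krull dimension less than $d$ and
\[
\frac{m^d}{d!}\leq\dim_kS/(\fa_m+I)<\infty\quad\text{for all }m\geq1.
\]
Then there is a valuation $w$ of $\Frac S$ such that $w\geq m$ on $\fa_m$ for all $m\geq0$, and $A_\theta(w)\leq N$ for all $e\geq1$ and all non-zero $\theta\in\Theta_e(S)$.
\end{proposition}
\begin{proof}
For $f\in S$, put
\[
\ord(f)=\sup\{m: f\in\fa_m\},\qquad\nu(f)=\lim_{j\to\infty}\frac{\ord(f^j)}{j}=\sup_{j\geq1}\frac{\ord(f^j)}{j}.
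\]
As for any spectral seminorm, the function $\mu=\nu\colon S\to[0,\infty]$ satisfies
\begin{equation}\label{e-axioms}
\begin{gathered}
\mu(1)=0,\qquad\mu(f+f')\geq\min(\mu(f),\mu(f')),\\
\mu(ff')\geq\mu(f)+\mu(f'),\qquad\mu(f^j)=j\mu(f)\quad(j\geq 1).
\end{gathered}
\end{equation}

\emph{Step 1: $\nu(c)$ is finite.} If $c^j\in\fa_m$ with $m\geq1$, then
\[
\frac{m^d}{d!}\leq\dim_kS/(\fa_1^m+I+c^jS)\leq j\dim_kS/(\fa_1^m+I+cS)\leq Cjm^{d-1},
\]
by the growth of the Hilbert--Samuel function of $S/(I+cS)$. Hence $m/j$ is bounded.

\emph{Step 2: the function $\mu=\nu$ satisfies}
\begin{equation}\label{e-jacobian}
\mu\big(\theta\,W_1(g_0,\dots,g_N)^e\big)\geq e\Big(\sum_{s=0}^N\mu(g_s)-N\Big)\quad\text{for all }\theta\in\Theta_e(S),\ g_s\in S.
\end{equation}
We may assume that $W_1(g)\neq0$. Choose real numbers $\lambda_s<\nu(g_s)$. There is a constant $C$ with $\ord(g^\beta)\geq\sum_s\beta_s\lambda_s-C$ for all $\beta$. Let $T$ be divisible by $e\,(N+1)!$, so that $e$ divides $e_T$. For each $s$, the sum of $\beta_s$ over all $\beta$ with $|\beta|=T$ equals $e_T$. Apply the Wronskian property to $\theta^{e_T/e}$ and to these monomials. By (\ref{e-monomials}),
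\[
\ord\Big(\big(\theta\,W_1(g)^e\big)^{e_T/e}\Big)\geq e_T\Big(\sum_s\lambda_s-N\Big)-CM.
\]
Since $M/e_T=(N+1)/T$ tends to zero, (\ref{e-jacobian}) follows.

\emph{Step 3: localisation.} Let $\mathcal N$ be the set of functions $\mu\colon S\to[0,\infty]$ with $\mu\geq\nu$ which satisfy (\ref{e-axioms}) and (\ref{e-jacobian}). For $\mu\in\mathcal N$ and $f\in S$ with $\mu(f)<\infty$, define the non-decreasing limit
\[
\mu_f(h)=\lim_{j\to\infty}\big(\mu(f^jh)-j\mu(f)\big).
\]
Then $\mu_f\geq\mu$ and $\mu_f(fh)=\mu(f)+\mu_f(h)$, and $\mu_f$ satisfies (\ref{e-axioms}). It also satisfies (\ref{e-jacobian}): apply that inequality for $\mu$ to the elements $f^jg_s$ and use
\[
W_1(f^jg_0,\dots,f^jg_N)=f^{j(N+1)}W_1(g_0,\dots,g_N).
\]
Thus $\mu_f\in\mathcal N$.

Let $\mathcal N'\subseteq\mathcal N$ consist of those $\mu$ with $\mu(ch)=\nu(c)+\mu(h)$ for all $h$. It contains $\nu_c$ by Step 1, and it is closed under $\mu\mapsto\mu_f$ and under suprema of chains. By Zorn's lemma it has a maximal element $w$. Then $w_f=w$ whenever $w(f)<\infty$, and so $w(fh)=w(f)+w(h)$ for all $f,h\in S$.

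\emph{Step 4: $w$ is finite on $S\setminus\{0\}$.} The ideal $\fp=w^{-1}(\infty)$ is prime and does not contain $c$. Suppose that $\fp\neq0$. At a smooth closed point of $V(\fp)\setminus V(c)$, we can choose local coordinates $g_1,\dots,g_N\in S$ with $g_1\in\fp$, and a local generator $\theta\in\Theta_1(S)$. Then $\theta\,W_1(1,g_1,\dots,g_N)\notin\fp$, which contradicts (\ref{e-jacobian}).

Therefore $w$ extends to a valuation of $\Frac S$, and $w\geq\nu\geq\ord$ on $S$. Every separating basis has the form $x_j=g_j/g_0$ with $g_s\in S$. By (\ref{e-w1}) and (\ref{e-jacobian}), we have $w(\theta(\dlog x)^e)\geq-eN$, that is, $A_\theta(w)\leq N$.
\end{proof}

We shall apply the proposition to the following rings.

\begin{lemma}\label{l-cone}
Let $Z$ be a normal affine variety of dimension $n$ with function field $F$, let $D$ be a Weil divisor on $Z$, and let $J$ be $\Z$ or $\Z_{\geq0}$. Suppose that the normal domain
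\[
S=\bigoplus_{j\in J}H^0(Z,jD)\,u^j\subseteq F(u)
\]
is finitely generated. Let $w$ be a valuation of $F(u)$ with $A_\theta(w)\leq n+1$ for all $e$ and all non-zero $\theta\in\Theta_e(S)$, and let $v=w|_F$. If $j\in J$, and $0\neq\vartheta\in\omega_F^{-e}$ satisfies $\dv\vartheta+jD\geq0$, then
\[
A_\vartheta(v)-\tfrac je\,w(u)\leq n+1.
\]
\end{lemma}
\begin{proof}
Define $\theta$ by $\theta\cdot(\eta\wedge\dlog u)^e=u^j\vartheta\,\eta^e$ for $\eta\in\omega_F$. The relative spectrum of $\bigoplus_{j'\in J}\OO_Z(j'D)u^{j'}$ over the smooth locus of $Z$ is a line bundle or a $\mathbb G_m$-torsor, its ring of functions is $S$, and $\theta$ is regular on it. Hence $\theta\in\Theta_e(S)$. Now restrict the supremum defining $A_\theta(w)$ to the bases $(x_1,\dots,x_n,u)$ with $x_s\in F$.
\end{proof}
\noindent Note that $S$ has dimension $n+1$, that $S_j\neq0$ for every $j\in J$, and that $S[1/c]$ is smooth for any non-zero $c\in\OO(Z)$ vanishing on the singular locus of $Z$.

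\section{Boundedness along a sequence of flips}\label{s-bounded}
We now prove the two bounds behind Theorem \ref{t-bounded}, in the following generality.

\begin{setting}\label{setting}
Let $U$ be a quasi-projective variety, and consider a finite or infinite sequence of diagrams
\[
X_i\longrightarrow Z_i\longleftarrow X_{i+1}\qquad(i=0,1,\dots)
\]
of small birational morphisms between normal $n$-dimensional varieties projective over $U$, where $X_i\to Z_i$ is not an isomorphism. Put $X=X_0$ and $F=k(X)$, and let $D_i$ denote the strict transform on $X_i$ of a $\Q$-divisor $D$ on $X$. We are given a uniformly klt pair $(X,\Delta)$, a $\Q$-divisor $0\leq\Gamma\leq\Delta$, and a finitely generated group $\Lambda$ of Weil divisors on $X$ such that $\Lambda_\Q$ contains $\Gamma$ and $P:=K_X+\Delta$. We assume that:
\begin{enumerate}
\item[(a)] for each $i$, the divisor $D_i$ is $\Q$-Cartier for every $D\in\Lambda$, and ample over $U$ for some $D\in\Lambda$;
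\item[(b)] $-P_i$ and $P_{i+1}$ are ample over $Z_i$, and for every $D\in\Lambda$ the divisor $D_i$ is numerically equivalent over $Z_i$ to a rational multiple of $P_i$;
\item[(c)] $P$ or $\Gamma$ is big over $U$.
\end{enumerate}
\end{setting}

Put $\Delta'=\Delta-\Gamma$. For a valuation $v$ on $X$, write
\[
a(v)=a(v;X,\Delta),\qquad a'_i(v)=a(v;X_i,\Delta'_i).
\]
Fix a separating basis $y$ of $F$, and let $V_l\subseteq k[y]$ be the space of polynomials of degree at most $l$, so that $\dim_kV_l\geq l^n/n!$. Adding to $\Lambda$ principal divisors and pullbacks of Cartier divisors on $U$ does not affect the assumptions. We may therefore suppose that $\Lambda$ contains an ample divisor $H$ with $V_l\subseteq H^0(X,lH)$ for all $l$. A constant is \emph{uniform} if it depends only on these data on $X$, and not on the sequence of diagrams or on $i$.

By (b), there is a unique surjection $\chi_i\colon\Lambda\to\Z$ such that $\chi_i(D)$ is a positive multiple, independent of $D$, of the degree of $D_i$ on a curve contracted over $Z_i$. We extend it linearly to $\Lambda_\Q$. Then $D_i$ is ample over $Z_i$ exactly when $\chi_i(D)>0$; in particular, $\chi_i(P)<0$.

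We record the consequences of the negativity lemma (\cite[Lemma 3.39]{KM98}). If $\chi_i(D)=0$, then $D_i$ and $D_{i+1}$ have the same pullback to a common model, so $D_{i+1}\equiv_{Z_i}0$. It follows that $-D_{i+1}$ is ample over $Z_i$ when $\chi_i(D)>0$, and then the pullback of $D_{i+1}$ minus that of $D_i$ is effective and non-zero. Hence
\begin{equation}\label{e-jump}
v(D_{i+1})-v(D_i)=\chi_i(D)\,g_i(v)\qquad(D\in\Lambda_\Q),
\end{equation}
where $g_i(v)\geq0$ for every valuation $v$ on $X$, and $g_i(\ord_E)>0$ for some prime divisor $E$ over $X$. The negativity lemma over $X_i$ also gives, for all $i$ and $j$,
\begin{equation}\label{e-nef}
v(D_j)\leq v(D_i)\quad\text{if $D_j$ is nef over $U$.}
\end{equation}

The next lemma is a valuative form of the observation of \cite{HQZ25} recalled in the introduction.

\begin{lemma}\label{l-estimate}
We have $a(v)\leq a_i'(v)$. Moreover, for every $D\in\Lambda$ there is a uniform constant $C_D$ such that $|v(D_i)|\leq C_D\,a'_i(v)$ for all $i$ and all valuations $v$ on $X$.
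\end{lemma}
\begin{proof}
We may assume that $a(v)$ is finite. Put $\delta(D)=v(D_i)-v(D)$. This is linear in $D$, and it vanishes on principal divisors and on pullbacks from $U$. By (\ref{e-jump}), we have $\delta(P)\leq0$. By (\ref{e-discrepancy}),
\[
a_i'(v)=a(v)-\delta(P)+v(\Gamma_i),
\]
which is a sum of three non-negative terms. Thus $a(v)\leq a'_i(v)$ and $\delta(\Gamma)\leq v(\Gamma_i)\leq a'_i(v)$. If $B$ is whichever of $P$ and $\Gamma$ is big over $U$, it follows that $\delta(B)\leq a_i'(v)$.

Choose $j>0$ and effective $\Q$-divisors $G^\pm\sim_{\Q,U}jB\pm D$ on $X$. Their strict transforms are effective and $\Q$-Cartier, so
\[
j\,a_i'(v)\pm\delta(D)\geq\delta(G^\pm)\geq-v(G^\pm).
\]
As $(X,\Delta)$ is uniformly klt, $v(G^\pm)$ and $|v(D)|$ are bounded by uniform multiples of $a(v)$. The lemma follows.
\end{proof}

\subsection{Denominators}
\begin{proposition}\label{p-denominators}
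There is a uniform bound for the denominators of the rational numbers $\ord_E(D_i)$, where $D\in\Lambda$ and $E$ is a prime divisor over $X$.
\end{proposition}
\begin{proof}
Let $r$ be the denominator of $\ord_E(D_i)$. After replacing $D$ by a multiple, we have $\ord_E(D_i)+\frac1r\in\Z$.

On a normal model over $X_i$ containing $E$, take a curve meeting $E$ transversally at a general point, and whose image in $X_i$ is a curve not contained in $\mathrm{Sing}\,X_i\cup\Supp D_i$. We obtain a smooth projective curve $B$, a point $b\in B$, and a rational map $\beta\colon B\dashrightarrow X_i$, defined at $b$, with $\ord_b(\beta^*D_i)=\ord_E(D_i)$. Let $Z=\Spec R$ be an affine neighbourhood of $x=\beta(b)$ on which, for some $r_0>0$, the divisors $r_0D_i=\dv h$, $r_0H_i$, and $r_0(K_{X_i}+\Delta_i')$ are principal. Put
\[
S=\bigoplus_{j\geq0}H^0(Z,jD_i)\,u^j,\qquad\tau=h^{-1}u^{r_0}.
\]
The ring $S$ is finite over $R[\tau]$, and $\tau S=\bigoplus_{j\geq r_0}S_j$.

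We lift $\beta$ to $\Spec S$. Choose $s\in k(B)^\times$ such that $\ord_b(s)=\ord_E(D_i)+\frac1r$, and such that $s^{r_0}/\beta^*h$ does not vanish at any other point of $B$ mapping to $x$. Let $\fp$ be the kernel of
\[
S\to k(B),\qquad fu^j\mapsto\beta^*(f)\,s^j.
\]
It is a prime of height $n$ in the smooth locus of $S$. The image of $S_j$ has order at least $j/r$ at $b$, and that of $\tau$ has order exactly $r_0/r$. Hence the finite set $V(\fp+\tau S)$ contains $\fm_x+S_{>0}$, which is the only point of $V(\tau)$ above $x$. After shrinking $Z$, it contains no other point. By the choice of $s$, the only point of $B$ lying over it is $b$, so
\[
1\leq\dim_kS/(\fp+\tau S)\leq r_0/r.
\]
The ring $S/\fp^{(m)}$ is one-dimensional, has generic length $\binom{m+n-1}{n}$, and $\tau$ is a non-zero-divisor on it. By the associativity formula for multiplicities,
\begin{equation}\label{e-length}
\binom{m+n-1}{n}\leq\dim_kS/(\fp^{(m)}+\tau S)\leq\frac{r_0}{r}\binom{m+n-1}{n}.
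\end{equation}
Put $\fa_m=\ini(\fp^{(m)})$. Filtering by the ideals $S_{\geq j}$, we see that the middle term of (\ref{e-length}) equals
\[
\dim_kS/(\fa_m+\tau S)=\sum_{0\leq j<r_0}\dim_kS_j/(\fa_m\cap S_j).
\]
In particular $\fa_1\neq S$, and $\fa_\bullet$ is Wronskian by Lemma \ref{l-filtrations}. Apply Proposition \ref{p-valuation} with $I=\tau S$, $d=n$, and a non-zero $c\in R$ vanishing on the singular locus. We get a valuation $w$, whose restriction $v=w|_F$ has a centre on $Z$. Since $\Delta'\geq0$, Lemma \ref{l-cone} applies with $j=0$ to a generator $\vartheta$ of $\OO_Z(-r_0(K_{X_i}+\Delta'_i))$. It yields
\[
a'_i(v)\leq n+1.
\]

Now we count sections. For $l$ divisible by $r_0$, let $h_l$ be an equation of $lH_i$ on $Z$, so that $h_lV_l\subseteq R$. By Lemmas \ref{l-polynomials} and \ref{l-estimate}, we have $v\leq C_1l$ on the non-zero elements of $h_lV_l$, where
\[
C_1=(n+1)(C_y+C_H)
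\]
is uniform. Fix non-zero elements $\sigma_j\in S_j$ for $0\leq j<r_0$. There is an integer $m=C_1l+O(1)$ such that $w<m$ on the non-zero elements of each $\sigma_jh_lV_l$. These spaces therefore inject into $S_j/(\fa_m\cap S_j)$, and
\[
r_0\,\frac{l^n}{n!}\leq\frac{r_0}{r}\binom{m+n-1}{n}.
\]
Letting $l\to\infty$, we conclude that $r\leq C_1^n$.
\end{proof}

\subsection{Classes of flipping curves}
\begin{proposition}\label{p-classes}
For every $L\in\Lambda$ there is a uniform bound for $|\chi_i(L)|$. In particular, the homomorphisms $\chi_i$ belong to a finite set which does not depend on the sequence.
\end{proposition}
\begin{proof}
Fix $i$, write $\chi=\chi_i$, and choose $D\in\Lambda$ with $\chi(D)=1$. Let $z\in Z_i$ be the image of a contracted curve on $X_i$, and let $Z$ be an affine neighbourhood of $z$. We use the same letter for a divisor on $X$ and its strict transform on $Z$. The ring
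\[
S=\bigoplus_{j\in\Z}H^0(Z,jD)\,u^j
\]
is finitely generated, because $D_i$ and $-D_{i+1}$ are ample over $Z$. No non-zero multiple of $D$ is principal near $z$, so $S_jS_{-j}\subseteq\fm_z$ for $j\neq0$. Hence $\fm=\fm_z\oplus\bigoplus_{j\neq0}S_j$ is a homogeneous maximal ideal.

Take the filtration of Lemma \ref{l-filtrations}(2) at $\fm$, and let $\fa_\bullet$ consist of its initial ideals. The $m$-th ideal contains the homogeneous ideal $\fm^m$, so passing to initial ideals preserves colengths. Thus $\fa_\bullet$ is a homogeneous Wronskian filtration with
\begin{equation}\label{e-colength}
\dim_kS/\fa_m=\binom{m+n}{n+1}.
\end{equation}
Let $w$ be given by Proposition \ref{p-valuation} with $I=0$ and $d=n+1$. The valuation $v=w|_F$ has a centre on $Z$, hence on $X_i$ and $X_{i+1}$. Put $g=g_i(v)$.

For divisible $j_0>0$, the divisors $j_0D_i$ and $-j_0D_{i+1}$ are globally generated over $Z$. Sections which do not vanish at the centres of $v$ give elements $\sigma_\pm\in S_{\pm j_0}$ with
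\[
w(\sigma_+)=j_0\big(w(u)-v(D_i)\big),\qquad w(\sigma_-)=j_0\big(v(D_{i+1})-w(u)\big).
\]
These numbers are non-negative and their sum is $j_0g$. So $w(u)=v(D_i)+tg$ for some $t\in[0,1]$. For $G\in\Lambda_\Q$, put
\[
\bar v(G)=(1-t)v(G_i)+t\,v(G_{i+1})=v(G_i)+\chi(G)\,tg,
\]
and put $\bar a=(1-t)a'_i(v)+t\,a'_{i+1}(v)$, that is, $\bar a=A_{\omega^{-1}}(v)-\bar v(K_X+\Delta')$ with $K_X=\dv\omega$.

Let $G\in\Lambda_\Q$ and let $\epsilon>0$ be rational. The divisor $(\chi(G)+\epsilon)D_i-G_i$ is ample over $Z$. Hence, for divisible $l$ and $j=l(\chi(G)+\epsilon)$, there is $f\in F^\times$ with $\dv f+jD\geq lG$ on $Z$ and $v(f)=l\,v(G_i)-j\,v(D_i)$. In other words,
\begin{equation}\label{e-transport}
\dv f+jD\geq lG,\qquad w(fu^j)=l\big(\bar v(G)+\epsilon tg\big).
\end{equation}

First take $G=K_X+\Delta'$. Then $\vartheta=f\omega^{-l}$ satisfies $\dv\vartheta+jD\geq l\Delta'\geq0$, and Lemma \ref{l-cone} gives $\bar a-\epsilon tg\leq n+1$. As $\epsilon$ is arbitrary,
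\[
a(v)\leq\bar a\leq n+1.
\]

Next take $G=H$ and $\epsilon$ with $\epsilon g\leq1$. Then $V_l'=fu^jV_l$ is contained in the single graded piece $S_j$. By (\ref{e-transport}) and Lemmas \ref{l-polynomials} and \ref{l-estimate}, we have $w\leq(C_1+1)l$ on its non-zero elements, where again $C_1=(n+1)(C_y+C_H)$.

It remains to move $V_l'$ into many different degrees. Put $q=|\chi(L)|$ and $t'=\min(t,1-t)$. By (\ref{e-jump}) and Lemma \ref{l-estimate},
\[
q\,t'g=t'\,|v(L_{i+1})-v(L_i)|\leq(1-t)|v(L_i)|+t\,|v(L_{i+1})|\leq(n+1)C_L.
\]
Choose the sign for which $w(\sigma_\pm)=j_0t'g$. Multiplying powers of $\sigma_\pm$ by finitely many fixed homogeneous elements, we get non-zero $\sigma_s\in S_{\pm s}$ for all $s\geq0$, with $w(\sigma_s)\leq st'g+O(1)$. The spaces $\sigma_sV_l'$, for $0\leq s<ql$, lie in pairwise distinct degrees, and $w<m$ on the non-zero elements of each of them for an integer
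\[
m=C_2l+O(1),\qquad C_2=C_1+1+(n+1)C_L.
\]
Since $\fa_m$ is homogeneous, their direct sum injects into $S/\fa_m$. By (\ref{e-colength}),
\[
ql\cdot\frac{l^n}{n!}\leq\binom{m+n}{n+1}.
\]
Letting $l\to\infty$ gives $q\leq C_2^{n+1}$, and $C_2$ is uniform. The last assertion follows by letting $L$ run through generators of $\Lambda$.
\end{proof}

\section{Termination}\label{s-termination}
\begin{theorem}\label{t-termination}
In Setting \ref{setting}, suppose that $P$ is $\Q$-linearly equivalent over $U$ to an effective $\Q$-divisor, or that $U$ is a point and $P$ is pseudo-effective. Then the sequence is finite.
\end{theorem}
\noindent The first alternative holds whenever $P$ is big over $U$.
\begin{proof}
Suppose that the sequence is infinite, and let $E$ be a prime divisor over $X$. We claim that $\ord_E(P_i)$ is bounded from below. If $P\sim_{\Q,U}G\geq0$, then
\[
\ord_E(P_i)-\ord_E(P)=\ord_E(G_i)-\ord_E(G)\geq-\ord_E(G).
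\]
In the second case, choose $0\leq G^\epsilon\sim_\Q P+\epsilon H$ for rational $0<\epsilon\leq1$. Computing degrees on a projective model containing $E$, we see that $\ord_E(G^\epsilon)$ is bounded independently of $\epsilon$. Apply the displayed inequality to $P+\epsilon H$, and let $\epsilon\to0$ with $i$ fixed. This proves the claim.

The sequence $\ord_E(P_i)$ is non-increasing by (\ref{e-jump}), and has bounded denominators by Proposition \ref{p-denominators}. So it is eventually constant. Since $\chi_i(P)<0$, this means that
\begin{equation}\label{e-stable}
g_i(\ord_E)=0\quad\text{for all but finitely many }i.
\end{equation}

By Proposition \ref{p-classes}, there is an index $i_0$ such that each $\chi_i$ with $i\geq i_0$ occurs infinitely often in the sequence. Choose $E$ with $g_{i_0}(\ord_E)>0$. By (\ref{e-stable}), there is a largest $i\geq i_0$ with $g_i(\ord_E)>0$. Pick $j>i$ with $\chi_j=\chi_i$, and pick $D\in\Lambda$ such that $D_j$ is ample over $U$. Then $\chi_i(D)=\chi_j(D)>0$. Summing (\ref{e-jump}) from $i$ to $j-1$, we obtain
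\[
\ord_E(D_j)-\ord_E(D_i)=\chi_i(D)\,g_i(\ord_E)>0.
\]
This contradicts (\ref{e-nef}).
\end{proof}

\subsection{Proof of Theorem \ref{t-main}}\label{ss-proof}
From now on, $k$ is only assumed to be perfect. If $Y\dashrightarrow Y'$ is a small birational map of $\Q$-factorial varieties projective over $U$, then by the negativity lemma a divisor is numerically trivial over $U$ if and only if its strict transform is. Hence strict transform identifies $N^1(Y/U)$ with $N^1(Y'/U)$.

\begin{proof}[Proof of Theorem \ref{t-main}]
Suppose that there is an infinite sequence of steps. Flips preserve the Picard rank over $U$ and divisorial contractions lower it. So from some pair $(Y,\Delta_Y)$ onwards all steps are flips. This pair still satisfies the same one of the conditions (1), (2), (3) as $(X,\Delta)$.

Put $\Gamma=\Delta_Y$, and let $\Lambda$ be generated by $K_Y$, the components of $\Delta_Y$, and finitely many divisors spanning $N^1(Y/U)$. Condition (a) of Setting \ref{setting} holds by the remark above, (b) holds because the flipping contractions have relative Picard rank one, and (c) is clear.

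Extend scalars to $\bar k$, and choose corresponding connected components of all the models. The components are conjugate, so each flipping contraction remains non-trivial on the chosen one. Conditions (a)--(c) are preserved, as are the assumptions on $(X,\Delta)$. By Lemma \ref{l-uniform}(1) or (2), the chosen component of $(X,\Delta)_{\bar k}$ is uniformly klt. Steps of the mmp can only decrease the pullback of the log canonical divisor, so the same holds for $(Y,\Delta_Y)_{\bar k}$ by Lemma \ref{l-uniform}(3). This contradicts Theorem \ref{t-termination}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-bounded}]
Define $\Gamma$ and $\Lambda$ on $X$ as in the previous proof. They do not depend on the sequence of flips. As $a_E(X_i,\Delta_i)+\ord_E(P_i)$ is an integer, the first assertion follows from Proposition \ref{p-denominators}. The homomorphism $\chi_i$ determines the ray of the $i$-th flip, so the second follows from Proposition \ref{p-classes}.
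\end{proof}

\subsection{An application}
Since the bounds do not depend on the sequence, we get slightly more than termination.

\begin{corollary}
Let $(X,\Delta)$ be as in Theorem \ref{t-main}, with $k$ algebraically closed. Up to isomorphism, there are only finitely many sequences of $(K_X+\Delta)$-flips over $U$ starting from $X$. In particular, their lengths are bounded.
\end{corollary}
\begin{proof}
These sequences are the vertices of a rooted tree. A flip is determined by its ray, so each vertex has finitely many successors by Theorem \ref{t-bounded}. There is no infinite branch by Theorem \ref{t-main}. By K\"onig's lemma, the tree is finite.
\end{proof}

\section{Lifts to characteristic zero}
In this section we deduce Theorem \ref{t-mixed} from Theorem \ref{t-termination}. The negativity lemma, and with it the remark opening Subsection \ref{ss-proof}, remains valid for projective schemes over an excellent base (see \cite[Section 2]{BMP23}).

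\begin{proof}[Proof of Theorem \ref{t-mixed}]
Suppose that there is an infinite sequence of steps $\XX_i\to\ZZ_i\leftarrow\XX_{i+1}$ with $\XX_0=\XX$, where the second arrow is an isomorphism if the step is divisorial. By induction, all special fibres are irreducible, and all these maps are isomorphisms at their generic points. Let $X_i$ and $Z_i$ be the normalisations of the special fibres of $\XX_i$ and $\ZZ_i$. The special fibres are principal divisors, so adjunction (\cite[Section 4.1]{Kol13}) gives
\[
K_{\XX_i}|_{X_i}=K_{X_i}+\Delta_i,\qquad\Delta_i\geq0.
\]
Here $X_0=X$ and $\Delta_0=0$, since $X$ is a normal Cartier divisor.

Let $\Sigma_i\subseteq\ZZ_i$ be the closed set over which at least one of the two maps is not an isomorphism. On a common normal model, let $G_i$ be the pullback of $K_{\XX_i}$ minus that of $K_{\XX_{i+1}}$. It is exceptional and anti-nef over $\ZZ_i$, and each fibre over $\Sigma_i$ contains a curve on which it is negative. By the negativity lemma, $G_i\geq0$ and its support contains the whole preimage of $\Sigma_i$. Restricting to the strict transform of the special fibre, we find that the pullback of $K_{X_i}+\Delta_i$ is at least that of $K_{X_{i+1}}+\Delta_{i+1}$. Thus, for every prime divisor $E$ over $X$,
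\begin{equation}\label{e-fibre}
a_E(X_i,\Delta_i)\leq a_E(X_{i+1},\Delta_{i+1}),
\end{equation}
and the inequality is strict if the centre of $E$ lies over $\Sigma_i$.

If $E$ is a prime divisor on $X_i$, then $a_E(X,0)\leq a_E(X_i,\Delta_i)\leq1$. As $X$ is terminal, $E$ is a divisor on $X$ and both inequalities are equalities. Hence $\Delta_i=0$, and $E$ does not lie over $\Sigma_j$ for any $j<i$. In particular, $X\dashrightarrow X_i$ extracts no divisors and $K_{X_i}$ is big.

Fix a non-zero pluricanonical form $\eta$ on $X$. It is regular in codimension one on every $X_i$. If a prime divisor $E$ on $X_i$ lies over $\Sigma_i$, then $a_E(X_{i+1},0)>1$ by (\ref{e-fibre}). So $\eta$ vanishes along $E$, and $E$ is not a divisor on any later model. This can happen only finitely many times. Therefore there is $i_0$ such that, for $i\geq i_0$, the $i$-th step is a flip and no prime divisor on $X_i$ or $X_{i+1}$ lies over $\Sigma_i$.

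For $i\geq i_0$, the morphisms $X_i\to Z_i\leftarrow X_{i+1}$ are thus small and birational. The flipping locus of $\XX_i$ is proper over $R$, so it meets the special fibre, and $X_i\to Z_i$ contracts a curve. Choose finitely many Cartier divisors on $\XX_{i_0}$ which span $N^1(\XX_{i_0}/R)$ and do not contain the special fibre. Let $\Lambda$ be generated by $K_{X_{i_0}}$ and their restrictions to $X_{i_0}$. For $i\geq i_0$, the map $\XX_i\dashrightarrow\XX_{i+1}$ is an isomorphism near every codimension one point of the special fibres, so restriction commutes with strict transform. Hence conditions (a) and (b) of Setting \ref{setting} are inherited from the schemes $\XX_i$, and (c) holds with $\Delta=\Gamma=0$.

Finally, extend scalars to the algebraic closure of the residue field and pass to connected components, as in the proof of Theorem \ref{t-main}. By Lemma \ref{l-uniform}, the pair $(X_{i_0},0)$ becomes uniformly klt. The infinite sequence $X_{i_0}\dashrightarrow X_{i_0+1}\dashrightarrow\cdots$ now contradicts Theorem \ref{t-termination}.
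\end{proof}

\end{document}
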